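# Quasi-Polynomial Learning of Intersections of Halfspaces on the Boolean Cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an intersection of $m$ arbitrary halfspaces can be learned to error $\varepsilon$ from uniformly random examples on $\{-1,1\}^n$ in time $n^{O(\log^4(m/\varepsilon))}$. In earlier bounds, the exponent grows polynomially in $m$ or in $1/\varepsilon$. The algorithm surrounds a current guess for one constraint by a gap that covers the estimation error. If few positive examples are lost, the guess is good enough. Otherwise the lost examples reveal a direction that has constant correlation with the error. The output is an intersection of $O(m\log(1/\varepsilon))$ halfspaces. The method needs only positive examples and tolerates arbitrary one-sided label noise. Under the Gaussian measure it runs in time $(nm/\varepsilon)^{O(\log(m/\varepsilon))}$.

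**Keywords:** intersections of halfspaces, reliable learning, residualization, reverse hypercontractivity, uniform distribution.

## 1. Introduction

Many sets are described by a long list of linear inequalities. Examples are the feasible sets of integer programs, the satisfying assignments of CNF formulas, and the acceptance regions of max-type simultaneous tests. Reconstructing such a set from random points labelled by membership is a classical problem of learning theory.

The problem becomes hard when both the number $m$ of inequalities and the accuracy $1/\varepsilon$ are large. A rejected point does not say which inequality it violates, and each inequality may matter on only a small part of the space. Approximation by polynomials is expensive, since the majority function already needs degree of order $1/\varepsilon^2$ for mean squared error $\varepsilon$.

For the uniform distribution on the cube, Klivans, O'Donnell and Servedio (2004) obtained running time $n^{O(m^2/\varepsilon^2)}$. Harsha, Klivans and Meka (2012) made the exponent polylogarithmic in $m$ for regular halfspaces, and Kane (2014) proved the bound $n^{O(\log m/\varepsilon^2)}$ for all halfspaces. With membership queries, Gopalan, Klivans and Meka (2012) obtained an exponent linear in $m$. Gaussian examples are treated by Klivans, O'Donnell and Servedio (2008), Vempala (2010) and Tikhonov and Vasilyan (2026), and polyhedra with a margin by Patel and Vempala (2026). For the special case of CNF formulas, the exponent $O(\log(m/\varepsilon))$ has been known since Verbeurgt (1990).

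Our method has a direct source in learning theory, discussed below. Its design also resembles the change-point procedure of Bücher and Decker (2026). They subtract a preliminary estimate from each coordinate and cut out a gap around the estimated location. They then show that a change either falls in the gap or is weak, and their error control for the unchanged coordinates holds whatever the other coordinates do. Our gap lies not on the time axis but in the normal direction of a facet, and we reuse the observations in the gap to improve the estimate. None of their theorems is needed.

The closest work on learning is that of Diakonikolas, Ren and Zarifis (2024), who learn one Gaussian halfspace in the reliable model of Kalai, Kanade and Mansour (2012). They extract directions from low-degree moments near the current guess and take steps that succeed only with some probability. Our outer loop is of the same kind. Their bound is not quasi-polynomial for strongly biased halfspaces, which are typical in a large intersection. Diakonikolas, Iakovidis, Kane and Ma (2026) study reliable learning of Gaussian multi-index models. Our Gaussian statements may overlap with that work, and we claim novelty only for the cube.

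As far as we know, it has remained open whether intersections of halfspaces can be learned on the cube with an exponent polylogarithmic in both $m$ and $1/\varepsilon$. We answer this affirmatively through three guarantees.

1. *Recovery of single constraints* (Theorem 3.2). From positive examples we build a quasi-polynomial list that contains a good substitute for any given valid constraint, whatever the other constraints are.
2. *Simultaneous recovery* (Theorem 3.3). A short selection from the list contains almost all positive examples and has almost the least measure attainable with $m$ constraints.
3. *Learning* (Theorem 3.4). Intersections of $m$ halfspaces are learnable in time $n^{O(\log^4(m/\varepsilon))}$, also under one-sided label noise.

All three rest on Theorem 3.1. It shows that the gradient of a smoothed set, evaluated at a random point, has a noticeable chance of being well correlated with the normal of a halfspace containing the set.

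Section 2 describes the algorithm, Section 3 states the guarantees, and Section 4 fixes the parameters. The proofs are in the supplement.

## 2. Methodology

### 2.1. Observation scheme and objectives

Let $n\ge2$, and let $(\Omega,\mu)$ be either the cube with the uniform measure or $\mathbb R^n$ with the standard Gaussian measure. A *halfspace* is a set $\{x\in\Omega:v\cdot x\le b\}$ with arbitrary real $v$ and $b$. An *$m$-polytope* is an intersection of at most $m$ halfspaces.

We observe independent draws from a distribution $\nu$ that is carried by an unknown $m$-polytope $K$. The basic case is $\nu=\mu(\cdot\mid K)$. The aim is to find a polytope $Q$ with $\nu(Q)$ close to one and $\mu(Q)$ not much larger than $\mu(K)$. The algorithm generates draws from $\mu$ itself.

The procedure has an accuracy parameter $\delta$. All other parameters are set in Section 4.

### 2.2. Gapped candidates and residuals

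A *node* is a triple $(b,w,\sigma)$. It represents the guess that some constraint has the form $v\cdot x\le b$, with a residual $u=v-w$ of Euclidean norm $|u|\le\sigma$. Its candidate halfspace and rejected region are
$$
H=\{x:w\cdot x\le b-R\sigma\},\qquad G=\Omega\setminus H. \tag{2.1}
$$
The gap $R\sigma$ is a high quantile of the residual noise $u\cdot x$. If the guess is correct, $H$ therefore excludes almost every point that violates the constraint.

The price is the loss of the positive examples in $G$. These satisfy both $v\cdot x\le b$ and $w\cdot x>b-R\sigma$, so
$$
u\cdot x<R\sigma . \tag{2.2}
$$
Thus the lost examples obey a linear inequality whose normal is the unknown residual.

### 2.3. Directions from random anchors

Let $Z\sim\mu$. Given $Z$, let $X$ have independent $\pm1$ coordinates with means $Z_i/2$ on the cube, and let $X\sim N(Z/2,\tfrac34I)$ in the Gaussian case. Then $X\sim\mu$. For $g\in L^2(\mu)$ define
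$$
Dg(z)=\mathbb E\big[(z/2-X)\,g(X)\mid Z=z\big]\in\mathbb R^n. \tag{2.3}
$$
We call $z$ an *anchor*. For nonnegative $g$, the vector $Dg(z)$ points against the shift of the local mean that is caused by weighting with $g$.

Let $(\chi_\alpha)$ be the Walsh or Hermite basis of Section A. Given draws $\xi_1,\dots,\xi_N$ from $\nu$ and a node with rejected region $G$, put
$$
\widetilde g=\sum_{|\alpha|\le d}\Big(\frac\delta N\sum_{s=1}^N\mathbf 1_G(\xi_s)\chi_\alpha(\xi_s)\Big)\chi_\alpha. \tag{2.4}
$$
This is the low-degree estimator of Linial, Mansour and Nisan (1993). Formula (C.1) evaluates $D\widetilde g$ explicitly. Whenever $D\widetilde g(z)\ne0$, let $a(z)=D\widetilde g(z)/\lambda$, where $\lambda$ is any number between $|D\widetilde g(z)|$ and $1.1\,|D\widetilde g(z)|$.

### 2.4. The candidate tree

The roots are the nodes $(b,0,1)$ with $b\in\kappa\mathbb Z\cap[-1,1]$. For each depth, draw a fresh batch of $N$ points from $\nu$ and $M$ anchors from $\mu$. All nodes at that depth share this batch. A node $(b,w,\sigma)$ has children of three types.

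- *Halving:* $(b,w,\sigma/2)$.
- *Anchor moves:* $(b,\,w+\sigma a(z)/120,\,\sigma)$, for each anchor $z$ in the batch with $D\widetilde g(z)\neq0$.
- *Coordinate moves:* $(b,\,w\pm\sigma\mathbf e_i/(64R),\,\sigma)$, for $i\le n$.

We generate all paths with at most $T_0$ halvings, $T_1$ anchor moves and $T_2$ coordinate moves. The list $\mathcal L$ consists of the halfspaces (2.1) of all nodes.

### 2.5. Stepwise selection

Draw $N'$ fresh points from each of $\nu$ and $\mu$, and let $\widehat\nu$ and $\widehat\mu$ be their empirical measures. Put
$$
\mathcal L'=\{H\in\mathcal L:\widehat\nu(H^c)\le2\delta\}.
$$
Start with $Q_0=\Omega$. Set $Q_{s+1}=Q_s\cap H$, where $H\in\mathcal L'$ minimizes $\widehat\mu(Q_s\cap H)$. The output is $Q=Q_J$, or $\Omega$ if $\mathcal L'$ is empty.

This is the usual greedy covering step. Its use for passing from reliable learning of single constraints to their combinations goes back to Kalai, Kanade and Mansour (2012).

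## 3. Theoretical Guarantees

### 3.1. Assumptions

We work in one of two settings.

**[A]** $\Omega=\{-1,1\}^n$ and $\mu$ is uniform.

**[B]** $\Omega=\mathbb R^n$ and $\mu$ is standard Gaussian.

The distribution $\nu$ is only required to have a bounded density with respect to $\mu$. Nothing is assumed about the weights, margins or mutual angles of the constraints.

All implied constants are absolute. Running times count arithmetic operations. Under [A], $\delta$ and $\lambda$ can be taken to be short rationals, and the same bounds then hold for bit operations.

### 3.2. Recovery of a direction

**Theorem 3.1 (Constant correlation at a random anchor).** *Let $R\ge1$ be an integer, let $\zeta=e^{-3200R^2}$, and let $u$ be a unit vector. Under [A], assume also that $|u|_\infty\le1/(32R)$. Suppose that $g:\Omega\to[0,1]$ has $\int g\,d\mu\ge e^{-R^2/2}$ and vanishes almost everywhere on $\{u\cdot x>2R\}$. Then there is a set $\mathcal Z$ with $\mu(\mathcal Z)\ge\zeta$ such that*
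$$
|Dg(z)|\ge2\zeta\quad\text{and}\quad u\cdot Dg(z)\ge\tfrac1{40}|Dg(z)|\qquad\text{for all }z\in\mathcal Z.
$$

The global mean shift caused by $g$ may be zero, for instance when $g$ is symmetric. A distant anchor overcomes this. If $z/2$ lies well beyond the constraint, weighting with $g$ must move the local mean back by order $R$ in direction $u$. Reverse hypercontractivity supplies enough anchors at which the total shift is also only of order $R$.

No convexity or smoothness of $g$ is used. This is why the other constraints do not interfere.

### 3.3. Recovery of single constraints

**Theorem 3.2 (List recovery).** *Let $\delta\in(0,1/2)$ and $\Lambda=\log(1/\delta)$, and suppose that $d\nu/d\mu\le1/\delta$. For every halfspace $h$ with $\nu(h)=1$, with probability at least $1-\delta$ the list $\mathcal L$ contains a halfspace $H$ with*
$$
\nu(H^c)\le\delta\quad\text{and}\quad\mu(H\setminus h)\le\delta. \tag{3.1}
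$$
*The construction uses $n^{O(\Lambda)}$ draws. Its running time, and hence $|\mathcal L|$, is at most $n^{O(\Lambda^4)}$ under [A] and $n^{O(\Lambda)}2^{O(\Lambda^2)}$ under [B].*

The halfspace $H$ need not be close to $h$, because $h$ may be far from tight for $\nu$. The two one-sided bounds in (3.1) are all that the selection step needs.

### 3.4. Simultaneous recovery

**Theorem 3.3 (Nearly smallest enclosing polytope).** *Let $m\ge1$, $\varepsilon\in(0,1/2)$ and $L=\log(m/\varepsilon)$, and suppose that $d\nu/d\mu\le1/\varepsilon$. Run the procedure with*
$$
J=\lceil m\log(2/\varepsilon)\rceil,\qquad\delta=\varepsilon/(8J).
$$
*For every $m$-polytope $K$ with $\nu(K)=1$, with probability at least $1-\varepsilon/4$ the $J$-polytope $Q$ satisfies*
$$
\nu(Q)\ge1-\varepsilon\quad\text{and}\quad\mu(Q)\le\mu(K)+\varepsilon.
$$
*The procedure uses $n^{O(L)}$ draws. It takes time $n^{O(L^4)}$ under [A] and $n^{O(L)}2^{O(L^2)}$ under [B].*

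If $\nu=\mu(\cdot\mid K)$ and $\mu(K)\ge\varepsilon$, it follows that
$$
\mu(Q\triangle K)=\mu(Q)-\mu(K)+2\mu(K\setminus Q)\le3\varepsilon.
$$
So positive examples alone suffice to recover $K$.

### 3.5. Learning from labelled examples

**Theorem 3.4 (Quasi-polynomial learning).** *Let $m\ge1$ and $\varepsilon\in(0,1/2)$. Suppose that we observe independent copies of $(X,Y)$, where $X\sim\mu$ and $Y\in\{0,1\}$. Within the sample and time bounds of Theorem 3.3, one can compute an intersection $Q$ of $O(m\log(1/\varepsilon))$ halfspaces with the following property. For every $m$-polytope $K$ with $\mathbb P(Y=1,X\notin K)=0$, with probability at least $2/3$,*
$$
\mathbb P(Y=1,X\notin Q)\le\varepsilon,\qquad
\mathbb P(Y\ne\mathbf 1_Q(X))\le\mathbb P(Y\ne\mathbf 1_K(X))+\varepsilon.
$$
*In particular, if $Y=\mathbf 1_K(X)$, then $\mu(Q\triangle K)\le\varepsilon$.*

The exponent improves on the $O(\log m/\varepsilon^2)$ of Kane (2014) once $1/\varepsilon$ exceeds a large multiple of $\log^{3/2}m$. When $m$ and $1/\varepsilon$ are polynomial in $n$, the running time is $n^{O(\log^4n)}$. Kane's algorithm tolerates two-sided label noise, which ours does not.

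Some growth of the exponent is unavoidable for algorithms that only estimate expectations. A clause is a halfspace, and a parity of $k$ bits is a conjunction of $2^{k-1}$ clauses. For $m\le n$, statistical query algorithms therefore have complexity $n^{\Omega(\log m)}$ (Blum et al., 1994).

We do not determine the best power of the logarithm under [A]. Three of our four powers come from the margin bound in Lemma C.3, and the fourth from the coordinate moves.

## 4. Choice of tuning parameters

Given $\delta$, set
$$
R=\Big\lceil\sqrt{2\log(2/\delta^2)}\Big\rceil,\qquad\zeta=e^{-3200R^2},\qquad\eta=\zeta^4,\qquad d=\lceil\log_2(1/\eta)\rceil,
$$
and let $\kappa=\kappa(\eta)$ be the margin from Lemma C.3. The path budgets are
$$
T_0=\lceil\log_2(2R/\kappa)\rceil,\qquad T_1=14400\,T_0,\qquad
T_2=\begin{cases}4096R^2T_0&\text{under [A]},\\0&\text{under [B]}.\end{cases}
$$
With $T=T_0+T_1+T_2$ and $q=\delta/(2T)$, the sample sizes are
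$$
N=\Big\lceil\frac{(n+1)^d}{q\eta}\Big\rceil,\qquad
M=\Big\lceil\frac2\zeta\log\frac1q\Big\rceil,\qquad
N'=\Big\lceil\frac{J\log(|\mathcal L|+1)+\log(4/\delta)}{\delta^2}\Big\rceil.
$$
These choices give
$$
e^{-R^2/2}\le\delta^2/2,\qquad\eta\le\delta^2/2,\qquad9\cdot10^4\zeta^2\le\zeta/2. \tag{4.1}
$$
The constants are chosen for ease of verification, and the algorithm is not meant for practical use.

---

# Supplement

## A. Notation and Definitions

We write $\|\cdot\|$ for the $L^2(\mu)$ norm of a scalar or vector-valued function. Under [A], let $\chi_\alpha(x)=\prod_ix_i^{\alpha_i}$ for $\alpha\in\{0,1\}^n$. Under [B], let $\chi_\alpha$, $\alpha\in\mathbb N_0^n$, be the orthonormal Hermite polynomials.

In both cases $|\alpha|=\sum_i\alpha_i$, and at most $(n+1)^d$ indices have $|\alpha|\le d$. We write $\widehat g(\alpha)=\int g\chi_\alpha\,d\mu$, and $g^{\le d}$ and $g^{>d}$ for the parts of $g$ of degree at most $d$ and above $d$.

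Hoeffding's lemma under [A], and direct computation under [B], give for unit vectors $y$ and $t>0$
$$
\mu(y\cdot x>t)\le e^{-t^2/2},\qquad
\mathbb E\big[e^{t\,y\cdot(z/2-X)}\mid Z=z\big]\le e^{t^2/2}. \tag{A.1}
$$

We use two published results.

**Fact A.1 (Reverse hypercontractivity; Borell, 1982; Mossel et al., 2006).** *Under [A] or [B], the pair $(Z,X)$ of Section 2.3 satisfies, for bounded measurable $\varphi,\psi\ge0$,*
$$
\mathbb E[\varphi(Z)\psi(X)]\ge\Big(\int\sqrt\varphi\,d\mu\Big)^2\Big(\int\sqrt\psi\,d\mu\Big)^2.
$$

This is the two-function inequality with correlation $1/2$ and both exponents equal to $1/2$.

**Fact A.2 (Main structural theorem of De, Diakonikolas, Feldman and Servedio, 2014).** *Under [A], there is an absolute constant $C$ with the following property. Let $s:\Omega\to\{-1,1\}$ be a linear threshold function, let $g:\Omega\to[-1,1]$ be arbitrary, and let $\eta\in(0,1/4]$. Put $\phi(x)=(1,x)\in\mathbb R^{n+1}$. Then*
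$$
\Big|\int(s-g)\phi\,d\mu\Big|\le e^{-C\log^3(1/\eta)}\quad\Longrightarrow\quad\int|s-g|\,d\mu\le\eta.
$$

## B. Proofs of Main Theorems

### Proof of Theorem 3.1

Put $\bar g(z)=\mathbb E[g(X)\mid Z=z]\in[0,1]$ and $U=\{z:u\cdot z\ge8R\}$. Lemma C.2 gives $\mu(U)\ge e^{-1536R^2}$. Since $\sqrt g\ge g$, Fact A.1 yields
$$
\int_U\bar g\,d\mu\ge\mu(U)^2\Big(\int g\,d\mu\Big)^2\ge e^{-3073R^2}\ge2\zeta.
$$
Define $\mathcal Z=\{z\in U:\bar g(z)\ge\zeta\}$. The left side is at most $\mu(\mathcal Z)+\zeta$, so $\mu(\mathcal Z)\ge\zeta$.

Fix $z\in\mathcal Z$ and let $\Delta=Dg(z)/\bar g(z)$. This is the mean of $z/2-X$ under the conditional law of $X$ reweighted by $g/\bar g(z)$. The reweighted law is carried by $\{u\cdot x\le2R\}$, and $u\cdot z/2\ge4R$. Hence
$$
u\cdot\Delta\ge2R. \tag{B.1}
$$

To bound $|\Delta|$, we use the usual proof of the level-one inequality. Let $y=\Delta/|\Delta|$. Jensen's inequality, the bound $g\le1$ and (A.1) give
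$$
\bar g(z)\,e^{t|\Delta|}\le\mathbb E\big[g(X)e^{t\,y\cdot(z/2-X)}\mid Z=z\big]\le e^{t^2/2}.
$$
Taking $t=80R$, we obtain
$$
|\Delta|\le\frac t2+\frac{\log(1/\zeta)}t=80R.
$$
Together with (B.1), this shows that $u\cdot\Delta\ge|\Delta|/40$ and $|\Delta|\ge2$. Multiplying by $\bar g(z)\ge\zeta$ completes the proof. ∎

### Proof of Theorem 3.2

Let $f=\delta\,d\nu/d\mu$. Then $0\le f\le1$, and $f=0$ almost everywhere outside $h$. Lemma C.3 provides $v$ with $|v|\le1$, a threshold $b\in\kappa\mathbb Z\cap[-1,1]$ and a set $E$ with $\mu(E)\le\eta$ such that, for $x\notin E$,
$$
x\in h\ \Rightarrow\ v\cdot x\le b-\kappa,\qquad x\notin h\ \Rightarrow\ v\cdot x>b. \tag{B.2}
$$
Call a node $(b,w,\sigma)$ with this value of $b$ *valid* if its residual $u=v-w$ satisfies $|u|\le\sigma$. The root $(b,0,1)$ is valid. We follow a path of valid nodes and stop as soon as $\nu(G)\le\delta$.

*Step 1: A valid node excludes the violators.* If $x\in H\setminus(h\cup E)$, then (2.1) and (B.2) give $u\cdot x>R\sigma\ge R|u|$. By (A.1) and (4.1),
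$$
\mu(H\setminus h)\le\eta+e^{-R^2/2}\le\delta.
$$
So a valid node at which we stop satisfies (3.1).

*Step 2: The path stops when $\sigma\le\kappa/(2R)$.* If $x\in(G\cap h)\setminus E$, then $u\cdot x<-\kappa+R\sigma\le-R\sigma$. Therefore
$$
\nu(G)\le\delta^{-1}\mu(G\cap h)\le\delta^{-1}(\eta+e^{-R^2/2})\le\delta.
$$

*Step 3: Progress when $\nu(G)>\delta$.* We distinguish three cases.

(i) If $|u|\le\sigma/2$, take the halving child. It is valid.

(ii) Suppose that $|u|>\sigma/2$, that [A] holds, and that $|u_i|>|u|/(32R)$ for some $i$. Then $|u_i|>\tau:=\sigma/(64R)$. The coordinate move with the sign of $u_i$ produces a residual $u'$ with
$$
|u'|^2=|u|^2-2\tau|u_i|+\tau^2\le|u|^2-\frac{\sigma^2}{4096R^2}. \tag{B.3}
$$

(iii) In the remaining case, put $g=f\mathbf 1_G$ and $g_0=f\mathbf 1_{G\setminus E}$. By (4.1),
$$
\int g_0\,d\mu\ge\delta\,\nu(G)-\eta\ge\delta^2/2\ge e^{-R^2/2}.
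$$
Almost every point where $g_0>0$ lies in $(G\cap h)\setminus E$. At such a point, (B.2) gives $u\cdot x<R\sigma<2R|u|$, as in (2.2). Thus Theorem 3.1 applies to $g_0$ and $\bar u=u/|u|$. Let $\mathcal Z$ be the resulting set of anchors.

Condition on the batches of all smaller depths. They determine the current node, while the current batch is independent of them. Each coefficient in (2.4) is an unbiased estimator of $\widehat g(\alpha)$ with variance at most
$$
\frac{\delta^2}N\int\chi_\alpha^2\,d\nu\le\frac1N.
$$
Hence $\mathbb E\|\widetilde g-g^{\le d}\|^2\le(n+1)^d/N\le q\eta$. By Markov's inequality, $\|\widetilde g-g^{\le d}\|^2\le\eta$ with probability at least $1-q$.

On this event, Lemma C.1 and the bounds $\|g\|\le1$ and $\|g-g_0\|^2\le\eta$ give
$$
\|D\widetilde g-Dg_0\|\le\|\widetilde g-g^{\le d}\|+2^{-d/2}+\|g-g_0\|\le3\zeta^2.
$$
The set where $|D\widetilde g-Dg_0|>\zeta/100$ therefore has measure at most $9\cdot10^4\zeta^2\le\zeta/2$. Removing it from $\mathcal Z$ leaves a set of measure at least $\zeta/2$. With probability at least $1-(1-\zeta/2)^M\ge1-q$, some anchor of the batch lies in that set. Let $z$ be the first such anchor.

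Since $|Dg_0(z)|\ge2\zeta$, the estimation error at $z$ is at most $|Dg_0(z)|/200$. It follows that
$$
\bar u\cdot D\widetilde g(z)\ge\Big(\frac1{40}-\frac1{200}\Big)|Dg_0(z)|=\frac{|Dg_0(z)|}{50},
\qquad
\lambda\le1.1\cdot1.005\,|Dg_0(z)|.
$$
So $|a(z)|\le1$ and $\bar u\cdot a(z)\ge1/60$. The corresponding anchor move produces a residual $u'$ with
$$
|u'|^2\le|u|^2-2\cdot\frac\sigma{120}\cdot\frac\sigma2\cdot\frac1{60}+\frac{\sigma^2}{14400}
=|u|^2-\frac{\sigma^2}{14400}. \tag{B.4}
$$
In cases (ii) and (iii) the residual shrinks, so the new node is valid.

*Step 4: The path stays in the tree.* By Step 2, at most $T_0$ halvings occur, and moves are made at no more than $T_0$ values of $\sigma$. At each value we start with $|u|^2\le\sigma^2$. By (B.3) and (B.4), that value accounts for at most $4096R^2$ coordinate moves and $14400$ anchor moves. Thus all three budgets are respected.

The path has length at most $T$, and each step fails with conditional probability at most $2q$. The total failure probability is at most $2qT=\delta$.

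*Step 5: Cost.* The numbers $R^2$, $d$ and $\log M$ are $O(\Lambda)$, and $TN=n^{O(\Lambda)}$. Computing the children of one node takes time $n^{O(\Lambda)}$. Counting roots, sequences of move types, and choices within each type, the number of nodes is at most
$$
(2/\kappa+1)\cdot3^{T+1}\cdot M^{T_1}\cdot(2n)^{T_2}.
$$
Under [A], Lemma C.3 gives $\log(1/\kappa)=O(\Lambda^3)$. Then $T_0$ and $T_1$ are $O(\Lambda^3)$ and $T_2=O(\Lambda^4)$, so there are $n^{O(\Lambda^4)}$ nodes. Under [B], $\log(1/\kappa)$ and $T$ are $O(\Lambda)$ and $T_2=0$, so there are $2^{O(\Lambda^2)}$ nodes. ∎

### Proof of Theorem 3.3

Write $K=h_1\cap\dots\cap h_m$, so that $\nu(h_j)=1$ for every $j$. Since $\delta\le\varepsilon$, Theorem 3.2 applies. With probability at least $1-m\delta$, the list contains $H_1,\dots,H_m$ such that each pair $(H_j,h_j)$ satisfies (3.1). Their intersection $K'$ has
$$
\mu(K')\le\mu(K)+m\delta.
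$$

There are at most $(|\mathcal L|+1)^J$ intersections of at most $J$ members of $\mathcal L$, and $K'$ is one of them because $J\ge m$. By Hoeffding's inequality and the choice of $N'$, with probability at least $1-\delta$ both $\widehat\mu$ and $\widehat\nu$ are accurate to within $\delta$ on all these sets. The total failure probability is at most $(m+1)\delta\le\varepsilon/4$.

On the remaining event, every $H_j$ belongs to $\mathcal L'$, and every $H\in\mathcal L'$ has $\nu(H^c)\le3\delta$. Consequently $\nu(Q^c)\le3J\delta\le\varepsilon$.

Let $r_s=\widehat\mu(Q_s)-\widehat\mu(K')$. The greedy choice implies
$$
r_s\le\sum_{j=1}^m\widehat\mu(Q_s\setminus H_j)\le m(r_s-r_{s+1}).
$$
Thus $r_{s+1}\le(1-1/m)r_s$, and $r_J\le e^{-J/m}\le\varepsilon/2$. We conclude that
$$
\mu(Q)\le\mu(K)+(m+2)\delta+\varepsilon/2\le\mu(K)+\varepsilon.
$$

Finally, $\Lambda=O(L)$, and the selection takes time $|\mathcal L|\cdot\operatorname{poly}(n,J,N')$. The stated bounds now follow from Theorem 3.2. ∎

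### Proof of Theorem 3.4

Let $p=\mathbb P(Y=1)$. With $O(\varepsilon^{-2})$ examples, estimate $p$ to within $\varepsilon/4$ with probability at least $9/10$. If the estimate is at most $3\varepsilon/4$, then $p\le\varepsilon$, and $Q=\varnothing$ satisfies both conclusions.

Otherwise $p>\varepsilon/2$. The law $\nu$ of $X$ given $Y=1$ then has density at most $2/\varepsilon$, and $\nu(K)=1$. Apply Theorem 3.3 with $\varepsilon/3$ in place of $\varepsilon$. By Markov's inequality, drawing $20/\varepsilon$ times the required number of examples yields enough positive ones with probability at least $9/10$. The total failure probability is below $1/3$.

On success,
$$
\mathbb P(Y=1,X\notin Q)=p\,\nu(Q^c)\le\varepsilon/3,
$$
and
$$
\mathbb P(Y=0,X\in Q)=\mu(Q)-p+p\,\nu(Q^c)\le\mu(K)-p+2\varepsilon/3.
$$
Since $\mu(K)-p=\mathbb P(Y\ne\mathbf 1_K(X))$, adding the two bounds finishes the proof. ∎

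## C. Supporting Results

**Lemma C.1 (Expansion of $D$).** *For $g\in L^2(\mu)$,*
$$
Dg=-\frac34\sum_\alpha2^{1-|\alpha|}\,\widehat g(\alpha)\sum_{i:\alpha_i\ge1}\sqrt{\alpha_i}\,\chi_{\alpha-\mathbf e_i}\,\mathbf e_i. \tag{C.1}
$$
*Moreover, $\|Dg\|\le\|g\|$ and $\|Dg^{>d}\|\le2^{-d/2}\|g\|$.*

**Lemma C.2 (Lower tail bound).** *Let $R$ and $u$ be as in Theorem 3.1. Then $\mu(u\cdot z\ge8R)\ge e^{-1536R^2}$.*

**Lemma C.3 (Margins outside a small set).** *For $\eta\in(0,1/4]$ there is a power of two $\kappa=\kappa(\eta)$ with*
$$
\log(1/\kappa)=O(\log^3(1/\eta))\ \text{ under [A]},\qquad\log(1/\kappa)=O(\log(1/\eta))\ \text{ under [B]},
$$
*such that the following holds. For every halfspace $h$ there are $v$ with $|v|\le1$, a threshold $b\in\kappa\mathbb Z\cap[-1,1]$ and a set $E$ with $\mu(E)\le\eta$ for which (B.2) holds outside $E$.*

Lemma C.2 is standard (see Montgomery-Smith, 1990), and Lemma C.3 is a dimension-free form of the low-weight approximation of De et al. (2014). We include proofs of both.

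### Proof of Lemma C.1

In both settings, $\mathbb E[\chi_\beta(X)\mid Z=z]=2^{-|\beta|}\chi_\beta(z)$. The $i$th coordinate of $D\chi_\alpha$ vanishes if $\alpha_i=0$. Otherwise it equals
$$
-\tfrac34\sqrt{\alpha_i}\;\mathbb E[\chi_{\alpha-\mathbf e_i}(X)\mid Z=z].
$$
Under [A] this follows from independence and $\mathbb E[(z_i/2-X_i)X_i\mid Z=z]=-3/4$. Under [B] it follows from Gaussian integration by parts.

By Cauchy–Schwarz, each coordinate of $D$ is continuous on $L^2(\mu)$, which proves (C.1). The terms belonging to different $\alpha$ are orthogonal, so
$$
\|Dg\|^2=\frac9{16}\sum_\alpha|\alpha|\,4^{1-|\alpha|}\,\widehat g(\alpha)^2.
$$
It remains to note that $k4^{1-k}\le2^{1-k}$ for $k\ge1$. ∎

### Proof of Lemma C.2

Under [B], the probability is at least the standard normal density at $8R+1$, which exceeds the stated bound.

Under [A], put $k=512R^2$, so that $u_i^2\le1/(2k)$ for all $i$. Form $k-1$ groups of coordinates, closing each group as soon as its squared norm reaches $1/(2k)$. Each of these groups has squared norm less than $1/k$. The remaining coordinates form a last group of squared norm at least $1/k$.

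Let $S=\sum u_iz_i$ be the sum over one group, and let $s^2=\mathbb ES^2$. Then $\mathbb ES^4\le3s^4$. The Paley–Zygmund inequality and symmetry give $\mathbb P(S\ge s/2)\ge3/32$.

The groups are independent. With probability at least $(3/32)^k\ge e^{-3k}$, we therefore have
$$
u\cdot z\ge\frac k{2\sqrt{2k}}=8R.\qquad∎
$$

### Proof of Lemma C.3

Let $s=2\cdot\mathbf 1_h-1$. It suffices to find $(b_0,v)$ of Euclidean norm at most one such that
$$
s(x)(b_0-v\cdot x)\ge2\kappa\qquad\text{outside a set of measure at most }\eta. \tag{C.2}
$$
Indeed, rounding $b_0$ toward zero to a multiple $b$ of $\kappa$ then gives (B.2).

Under [A], put $\theta=e^{-C\log^3(1/\eta)}/\sqrt2$, with $C$ and $\phi$ as in Fact A.2. Let $c\in\mathbb R^{n+1}$ minimize the convex function
$$
\int\big(1-s(x)\,c\cdot\phi(x)\big)_+\,d\mu(x)+\frac{\theta^2}2|c|^2.
$$
Its value at zero is one, so $|c|\le\sqrt2/\theta$. The first-order condition gives a function $\omega:\Omega\to[0,1]$ that equals one wherever $s\,c\cdot\phi<1$ and satisfies
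$$
\int\omega s\phi\,d\mu=\theta^2c.
$$
The function $g=(1-\omega)s$ takes values in $[-1,1]$, and
$$
\Big|\int(s-g)\phi\,d\mu\Big|=\theta^2|c|\le\sqrt2\,\theta.
$$
Fact A.2 now shows that $\int\omega\,d\mu=\int|s-g|\,d\mu\le\eta$. Hence $s\,c\cdot\phi\ge1$ outside a set of measure at most $\eta$. Take $(b_0,-v)=\theta c/\sqrt2$, and let $\kappa$ be the largest power of two with $2\kappa\le\theta/\sqrt2$. This proves (C.2).

Under [B], write $h=\{v\cdot x\le b_0\}$ with $|v|^2+b_0^2=1$. Let $\kappa$ be the largest power of two with $t:=2\kappa\le\eta^2$, and let $E=\{|b_0-v\cdot x|<t\}$. If $|v|\ge\sqrt t$, the bound on the normal density gives $\mu(E)\le\sqrt t$. If $|v|<\sqrt t$, then $|b_0|-t\ge1/2$, and Chebyshev's inequality gives $\mu(E)\le4t\le\sqrt t$. In both cases $\mu(E)\le\eta$, and (C.2) holds outside $E$. ∎
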